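# Infinite Randomness at Arbitrarily Weak Disorder in Interacting Random-Exchange Spin-1/2 Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spin-1/2 XXZ chain with random transverse exchange. For any nonzero disorder with couplings bounded away from zero and infinity, we prove random-singlet scaling on an interval of anisotropies $0\le\Delta\le\Delta_0$. The average transverse correlation has the universal decay exponent 2, typical correlations decay at least as a stretched exponential, and the logarithm of the gap obeys a Brownian limit law. In this range the proposed weak-disorder phase with non-universal exponents does not exist.

---

Whether a quantum critical ground state survives quenched disorder is a basic question about low-dimensional magnets. Spin chains are its standard testing ground, because both their clean and their strongly disordered limits can be analyzed. The difficulty is to connect these limits when the particles interact.

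The strong-disorder renormalization group (SDRG) [1] predicts that exchange disorder drives the XXZ chain to an infinite-randomness fixed point [2,3]. Average correlations should decay as $r^{-2}$, while typical correlations and gaps should be exponentially small in the square root of the length [3,4]. Hamacher, Stolze and Wenzel [5] instead found numerically a weak-disorder phase with continuously varying exponents. Later numerical work attributed this to a slow crossover [6,7]. The SDRG itself is uncontrolled at weak disorder. The proofs of infinite-randomness behavior known to us concern free fermions [8] or the classical random-field chain [9].

In this Letter we settle the question for weak interaction. We show that random-singlet scaling, once it holds with sufficient accuracy at one length, holds at all larger lengths. No decimation rule is assumed.

We consider the open chain of Ref. [5],

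$$H=\sum_j\big[\lambda_j(S^x_jS^x_{j+1}+S^y_jS^y_{j+1})+\Delta S^z_jS^z_{j+1}\big].\tag{1}$$

The $\lambda_j$ are independent and identically distributed in a compact subset of $(0,\infty)$, with $s_0^2=\operatorname{Var}\ln\lambda_j>0$. This includes the uniform distribution on $[1-W,1+W]$ for every $0<W<1$. An overbar denotes the disorder average.

**Theorem.** *There is $\Delta_0>0$ such that the following holds for $0\le\Delta\le\Delta_0$. Uniformly over chains of even length containing $[i-r,i+2r]$, the ground state satisfies*

$$(-1)^r\,\overline{\langle S^x_iS^x_{i+r}\rangle}=r^{-2+o(1)},\qquad \overline{|\langle S^z_iS^z_{i+r}\rangle|}\le r^{-2+o(1)},\tag{2}$$

$$\lim_{\varepsilon\to0}\limsup_{r\to\infty}\operatorname{Prob}\big(|\langle S^\alpha_iS^\alpha_{i+r}\rangle|>e^{-\varepsilon\sqrt r}\big)=0\qquad(\alpha=x,z).\tag{3}$$

*There is also $s>0$ such that the gap $G_L$ and the end-to-end correlation of a chain of even length $L$ obey*

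$$\frac{\big(-\ln G_L,\ -\ln|\langle S^x_1S^x_L\rangle|\big)}{s\sqrt L}\ \Longrightarrow\ (U_B,\ U_B-B_1),\tag{4}$$

*where $B$ is standard Brownian motion and $U_B=\max_{0\le t\le t'\le1}(B_{t'}-B_t)$.*

The proof compares the chain with a free chain in an effective potential. Statements (I)–(III) below are exact preliminaries. Statement (IV) shows that a large rise of the potential has a tunneling rate defined up to a constant factor. Statement (V) uses these rates to correct the potential, and (VI) iterates the correction.

Scale the energy so that $\lambda_-\le\lambda_j\le1/2$, and assume $\Delta\le\lambda_-/2$. Until (VI) is proved, constants $c,C$ depend only on $\lambda_-$. Rotating every second spin and dropping a factor $1/4$ gives

$$H=-\sum_j[\lambda_j(a_j+b_j)+\Delta a_jb_j].$$

In Pauli matrices, $a_j=X_jX_{j+1}$ and $b_j=Y_jY_{j+1}$ for odd $j$, with the two exchanged for even $j$.

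The same algebra, with the same normalized trace, is realized by an Ashkin–Teller chain [10] with two Ising spins $\sigma,\sigma'$ on each odd bond. There $a_j=\sigma^x_j$ for odd $j$ and $a_j=\sigma^z_{j-1}\sigma^z_{j+1}$ for even $j$, and $b_j$ is the same in $\sigma'$. An even end bond produces a site without transverse field, which we call a *wall*. Each wall doubles all multiplicities.

Expanding in the projectors $(1+a_j)/2$ and $(1+b_j)/2$ gives a two-color random-cluster model [11–13]. Every bond $j$ carries a vertical time line. An event at $(j,t)$ cuts line $j$ and bridges lines $j\pm1$, in one color or in both. The Poisson intensities of single and double events are $\lambda_j-\Delta$ and $\Delta$ for odd $j$, and $2(\lambda_j-\Delta)$ and $4\Delta$ for even $j$. Each cluster of odd lines, in each color, has weight 2. We use the following standard properties.

- Paths on odd and on even lines are planar duals, and the model is symmetric under this duality.
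- The FKG inequality holds, and conditional laws in a box lie between the free and wired laws.
- Conditional intensities are within constant factors of the Poisson intensities (finite energy).
- Given the double events, the colors are independent copies of one Ising random-cluster model.

Writing $X_xX_y$ as a product of bond operators shows that

$$\langle X_xX_y\rangle=P(\text{an odd path of one color and an even path of the other join }x\text{ to }y).\tag{5}$$

The paths start and end at time zero on the lines adjacent to $x$ and $y$. In the same way, $|\langle Z_xZ_y\rangle|$ is at most the probability of either connection.

A *segment* is an interval of bonds $I=[u,v]$ whose ends have equal parity. Unless stated otherwise, its paths have that parity and the first color. We describe odd segments. For even ones, replace $V$ by $-V$ below.

Let $V$ be a function on sites, called the potential. Put $h=V(v+1)-V(u)$. Let $U$ be the largest rise $V(y)-V(x)$ with $x\le y$ in $I$, and let $U+\theta$ be the largest sum of two nonoverlapping rises. Then $\theta\ge0$, and $\theta$ exceeds neither the largest rise nor the largest fall.

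Write $P_{I,T}$ for the free law in $I\times[-T,T]$, and put $\chi(I)=\int P_{I,\infty}((u,0)\leftrightarrow(v,t))\,dt$. An interval is *tame with error $\kappa$* if it has a potential with steps at most $\kappa$ such that all its segments satisfy, for $T\ge e^{\theta+\kappa}$,

$$P_{I,T}((u,0)\leftrightarrow(v,0))\ge e^{h-U-\kappa},\tag{6a}$$

$$P_{I,3T}(\text{no vertical crossing of }I\times[-T,T])\le Te^{\kappa-U},\tag{6b}$$

$$\chi(I)\ge e^{h-\kappa}.\tag{6c}$$

We begin with the exactly solvable case.

**(I)** *For $\Delta=0$ and any $0<\lambda_j\le1$, the bounds (6) hold with $V(j+1)-V(j)=(-1)^j\ln\lambda_j$ and $\kappa=C\ln(2+|I|+\sum_I|\ln\lambda_j|)$, where $C$ is absolute.*

An Ising chain with $N$ spins has fermion energies $2\epsilon_1\le2\epsilon_2\le\dots$, where the $\epsilon_k$ are the singular values of the bidiagonal coupling matrix. The nonzero entries of its inverse are, up to sign, exponentials of increments of $V$, the largest being $e^U$. The nonzero $2\times2$ minors are products of two such exponentials over disjoint intervals. Hence

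$$e^{-U}/N\le\epsilon_1\le e^{-U},\qquad \epsilon_2\ge e^{-\theta}/N^2.$$

The Fourier transform of the end-to-end correlation at frequency $2\omega$ is $e^h\prod_k(1+\omega^2/\epsilon_k^2)^{-1}$. Thus $\chi=e^h$, and the equal-time correlation is at least $ce^h\epsilon_1/\sqrt N$. The free boundary state is even and has ground-state overlap at least $2^{-N/2}$. Its effect at time distance $T$ is therefore at most $C^Ne^{-T\epsilon_2}$, which gives (6a).

On a cylinder of circumference $6T$, the probability of having no winding path is $\langle\prod\sigma^x\rangle=\prod_k\tanh(6T\epsilon_k)\le6T\epsilon_1$. Up to the same error, only the two lowest states contribute. The odd one does not contribute to the event in (6b), so the ground-state probability of that event is at most $12T\epsilon_1$ plus this error. ∎

For $\Delta>0$, comparing conditional intensities shows that each color dominates the Ising model with couplings $\lambda_j$ on even bonds and $\lambda_j+\Delta$ on odd bonds. So any $L\ge2$ bonds are tame, for the potential in (I), with error

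$$C(\ln L+\Delta L).\tag{7}$$

We will reduce this error below $\sqrt L$ at all large lengths. This requires two inequalities for the interacting chain.

**(II)** *If $E_N\le E_N'$ are the two lowest levels with $N$ up spins, then*

$$E_N\le\tfrac12(E_{N-1}+E_{N+1})\le E_N'.$$

We use a form of the Lee–Yang property [14], which has recently also given gap bounds in a field [15]. A polynomial is *stable* if it has no zeros with all variables in the upper half-plane. A linear map on multiaffine polynomials preserves stability if its image of $\prod_j(z_j+w_j)$ is stable [16]. A quadratic form with nonnegative coefficients is stable exactly when its matrix has one positive eigenvalue [17]. Limits, derivatives and setting variables to zero preserve stability or give zero.

Identify a set $x$ of up spins with the monomial $z^x$. For the evolution of one bond over time $t$, the image just mentioned is

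$$a(z_1z_2+w_1w_2)+b(z_1w_1+z_2w_2)+c(z_1w_2+z_2w_1),$$

with $a=e^{-t\Delta}$, $b=e^{t\Delta}\sinh2t\lambda$ and $c=e^{t\Delta}\cosh2t\lambda$. It is stable because $a,b,c$ obey the triangle inequalities when $|\Delta|\le\lambda$. By Trotter's formula, $\sum_{x,y}T_{xy}z^xw^{y^c}$ is stable for $T=e^{-tH}$.

Let $x,y$ differ by moving one spin, and extract the quadratic form in the four variables of the two sites involved. Its determinant is nonpositive. As in Ref. [18], this says that

$$\sqrt{T_{xx}T_{yy}},\qquad T_{xy},\qquad \sqrt{T_{x\cup y,x\cup y}\,T_{x\cap y,x\cap y}}$$

obey the triangle inequalities. Bounding the third by the sum of the others and letting $t\to\infty$ gives the first claim. For the second, choose $x,y$ where the ratio of the two lowest eigenvectors differs. Then $T_{xx}T_{yy}-T_{xy}^2$ is at least a positive multiple of $e^{-t(E_N+E_N')}$. The difference of the first two numbers is thus at least a multiple of $e^{-tE_N'}$, and it is bounded by the third. ∎

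A chain with an odd number of sites has a ground doublet. Let $\mu^{\rm l},\mu^{\rm r}$ be the values of $\langle\uparrow|S^+|\downarrow\rangle$ at its two ends. Its Ashkin–Teller form has one wall, which we fix to plus, and one free end $p$. Attaching an uncoupled spin there represents $\sigma_p,\sigma_p'$ by the operators $a,b$ of the new bond. Since $a+b$ moves a spin and $a-b$ creates or removes a pair,

$$\langle\sigma_p\rangle=\mu,\qquad \langle(\sigma_p-\sigma_p')(t)\,(\sigma_p-\sigma_p')(0)\rangle=4\langle\uparrow|S^-(t)S^+(0)|\uparrow\rangle.\tag{8}$$

**(III)** *For a segment $[u,v]$, one has $\lambda_u\chi([u,v])\,\mu^{\rm l}\le\mu^{\rm r}$, where the amplitudes belong to the chain with bonds $[u+1,v]$.*

The argument is a path exchange of the kind used for double dimers and height functions [19]. Superpose the world lines of one copy on sites $1,\dots,N$ and a second on sites $2,\dots,N$. A jump has weight $2\lambda_jdt$, and antiparallel neighbors gain $e^{2\Delta dt}$.

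In the first copy, create a particle at $(1,t)$ and remove one at $(N,0)$. In the second, remove one at $(2,t)$. At times $\pm\beta$, let the first copy be half filled and agree with the second on their common sites. Let site 1 be initially empty and finally filled.

The points of the common sites occupied in exactly one copy, joined by the jumps, form disjoint curves. Orient them upward where the first copy is occupied. They are the level lines of an integer function, which along site 1 equals the occupation $n_1$ before $t$ and $n_1-2$ afterwards. Its boundary values lie in $\{0,1\}$ below the insertions and in $\{-1,-2\}$ above them. Hence one curve joins $(2,t)$ to $(N,0)$.

Exchange the copies along this curve. This map is injective. Afterwards the first copy has no insertion but an extra jump across bond 1, and the second has only the removal at $(N,0)$. All boundary values now lie in $\{0,1\}$.

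Take as reference the orientation that keeps the function in $\{0,1\}$ everywhere. In it, neighboring curves are antiparallel, and so are spins 1 and 2 of the first copy wherever a curve occupies site 2. The $\Delta$ weights therefore form a ferromagnetic Ising model in a nonnegative field, with one spin per curve. The exchange flips one frozen spin to plus and leaves all other frozen spins at plus. It cannot decrease the sum over closed curves. Integrating over $t$ and letting $\beta\to\infty$ proves the claim, since $\chi=2\int\langle S_1^+(t)S_N^-(0)\rangle dt$. ∎

This determines the potential up to its error. An interval $J$ with an even number of bonds gives an odd segment $J_{\rm o}$ and an even segment $J_{\rm e}$ on deleting one end bond. By (III) and its mirror image, $\chi(J_{\rm o})\chi(J_{\rm e})\le C$. Define

$$\Phi(J)=\tfrac12\ln[\chi(J_{\rm o})/\chi(J_{\rm e})].$$

This variable depends only on the couplings in $J$. Its law is symmetric by reflection, and $|\Phi(J)|\le C|J|$ by finite energy. On a tame interval, (6c) gives

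$$\Phi(J)=(\text{increment of }V\text{ over }J)+O(\kappa).\tag{9}$$

We now construct the tunneling rates. Work within $L$ bonds, with $L$ large and $\ln L\le\kappa\le L$. Call a quantity *negligible* if it is $O(e^{-L^4})$. Fix $\gamma$ and $g$, with $g/\kappa$ larger than a sufficiently large constant, and divide time into slices of length $\tau=e^\gamma$.

A *link* is a tame segment with the following properties, each up to $O(\kappa)$. Its ends are the minimum and maximum of $V$, its height is $h\ge\gamma+2g$, and its falls are at most $\gamma-3g$. Consecutive links alternate between odd (rising) and even (falling). Their end sites are called *junctions*.

By (6a), under any boundary condition, a path of duration $e^{\gamma-3g+C\kappa}$ joins the ends of a link at a prescribed time with probability at least $e^{-C\kappa}$. Simultaneous paths of this kind in consecutive links form a *barrier*. By repeated trials, a given slice contains a barrier across three given consecutive links, except with negligible probability.

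A *window* consists of two slices. Its *box* includes two further slices above and below. By (6b), under any boundary condition on the box,

$$P(\text{link }i\text{ has no vertical crossing of the window})\le\tau e^{C\kappa-h_i}.\tag{10}$$

Let $\mathcal E_i$ be the event that a path of parity opposite to link $i$ crosses this link and both its neighbors horizontally within the window.

**(IV)** *On three consecutive links in a tame interval, $P(\mathcal E_i)=\tau e^{-h_i+O(\kappa)}$ for every boundary condition on the box. On five such links centered at $i$, there is $\rho_i$ with $\rho_i\le P(\mathcal E_i)\le C\rho_i$ for every boundary condition.*

We first decouple in space. Put an odd link on a cylinder of circumference between $e^{\gamma-g}$ and $6\tau$, with free sides. Anything attached on its left multiplies its Ashkin–Teller weight by a function $F\ge0$ of the spins on its first line. By the cluster representation, $F$ is a sum of even spin products with nonnegative coefficients, also when an event is imposed on the attached part. Deleting the first bond has this form too. With $F'$ such a function on the right,

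$$1\le\frac{\langle FF'\rangle}{\langle F\rangle\langle F'\rangle}\le1+o(1).\tag{11}$$

The lower bound is the Griffiths–Ginibre inequality [20]. For the upper bound, discretize time. Given $\sigma\sigma'$, the spins $\sigma$ form an Ising ferromagnet. Let $\xi$ be its random-cluster bonds, along which both spins are constant. Exploring the leftmost winding $\xi$-circuit and using [20] gives

$$\langle F'\rangle\ge P(\xi\text{ winds})\,\langle F'\rangle_{\text{first line plus}}\ge P(\xi\text{ winds})\,\langle FF'\rangle/\langle F\rangle.$$

Now $1-P(\xi\text{ winds})$ is the ratio of the partition functions with both spins antiperiodic and both periodic. That ratio also equals the probability that neither color winds. Overlapping crossings from (6a) and (6b) show that it is $o(1)$, which proves (11).

We next count low-lying states. For each junction, consider the chain of sites strictly between its neighboring junctions, or up to the end of the system. This chain has a ground doublet. Given the double events, the second correlation in (8) is twice an Ising covariance. It is bounded by four times the change in the probability that $(p,t)$ meets the wall when $(p,0)$ is wired to the wall.

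Couple these two Ising laws monotonically and reveal successive time slabs. In each slab, explore the lowest odd path of a barrier in the smaller configuration, and the lowest even path in the larger one. (At an end junction there is only one path.) If they exist, both configurations contain them. They induce the same boundary condition, so the configurations can be coupled identically afterwards. On failure, reveal the rest of the slab.

The worst-case probabilities of the two paths are monotone functions of the double events in disjoint boxes. Averaging these events box by box gives success probability at least $e^{-C\kappa}$ per slab. Thus (8) decays at rate at least $e^{-\gamma+3g-C\kappa}$. By Perron–Frobenius, this bounds the gap to $S^z=3/2$. By (II), half of it bounds the whole gap above the doublet.

Put $\beta=e^{\gamma-g}$ and $\mathcal D=Z(\beta)^2/Z(2\beta)$. Each junction chain has $\mathcal D\le2+o(1)$. By (11), the partition function of several links is, up to $1+o(1)$, the product over junction chains divided by the product over link interiors. Each interior has $\mathcal D\ge1$.

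Consider three or five links, the outer ones odd, with or without the two end bonds. If $k$ links are odd, we obtain $\mathcal D\le4^k+o(1)$, including wall multiplicities.

We finally decouple in time. Let $v_\alpha$ fix the spins on each odd link to one of four constant values and sum over all other spins. Put $\psi_\alpha=e^{-2\tau H}v_\alpha$. With probability $1-o(1)$, every link has vertical crossings in both colors joining the corresponding boundary arcs. This follows from (6b), because the top and bottom conditions favor each link's own parity. Hence both matrices

$$\langle\psi_\alpha,\psi_{\alpha'}\rangle,\qquad\langle\psi_\alpha,e^{-2\tau H}\psi_{\alpha'}\rangle\tag{12}$$

are multiples of $\mathbf 1+o(1)$.

The all-plus entry of $e^{-4\tau H}$ is its largest, so it is at least $e^{-CL}Z(4\tau)$. By the min–max principle, $4^k$ levels lie within $CL/\tau=o(1/\beta)$ of the ground energy. Set that energy to zero. Then $Z(\beta)\le\mathcal D$, so every further level exceeds $1/\beta$. The $\psi_\alpha$ therefore span the low-energy space, up to negligible errors.

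Let $O$ be the transfer operator of a window restricted to $\mathcal E_i$, and let $v$ be the free or all-plus boundary state. The cluster representation shows that $\langle\psi_\alpha,O\psi_{\alpha'}\rangle$ and $\langle\psi_\alpha,e^{-2\tau H}v\rangle$ are nonnegative and largest when all indices are plus. Expanding in the $\psi_\alpha$ and using (12), we find that $P(\mathcal E_i)$ is within a constant factor of

$$\langle\psi_+,O\psi_+\rangle\big/\langle\psi_+,e^{-2\tau H}\psi_+\rangle.$$

This holds for free or wired top and bottom, and on the cylinder. Negligible errors do not matter, since finite energy gives $P(\mathcal E_i)\ge e^{-CL}$.

On five links, (11) applied to the two outer links shows that the cylinder probability is insensitive to the side conditions. The free and wired boxes are therefore comparable, which proves the second claim.

On three links, the upper bound is (10). Let $h_*$ be the smallest of the three heights. For their union, $h-U=h_*-h_i+O(\kappa)$ and $\theta\le h_*+O(\kappa)$. By (6a), it is crossed within time $T=e^{h_*+C\kappa}$ with probability at least $e^{h_*-h_i-C\kappa}$.

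If every slice has a barrier, such a crossing produces one between two consecutive barriers, hence within a window. Enlarge the free box by a few slices and take a union bound over its $O(T/\tau)$ windows. Since top and bottom conditions cost only a constant, the lower bound follows. ∎

**(V)** *Let $V$ be a potential on at most $L$ bonds, for which every interval of at most $\ell$ bonds is tame with error $\kappa\in[\ln L,L]$. For a sufficiently large constant $C_0$, suppose that $\gamma_0\ge C_0n\kappa$ and that*

*(i) $V$ varies by less than $\gamma_0$ over any $L/n$ bonds;*

*(ii) any $\ell/20$ consecutive bonds contain a rise and a fall of size $2\gamma_0$.*

*Then the whole interval is tame with error $C(\kappa+n\ln n)$.*

*Suppose instead that tameness is known only away from three intervals, the defects, on which $V$ is constant. Then the error is $C(\kappa+n\ln n+\Gamma)$, where $\Gamma\le L$ bounds the defect lengths and the variation of $V$ over $\ell$ bonds.*

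We choose the links as in the random-walk picture of the SDRG [21]. Let $\mathcal N(t)$ be the largest number of successive alternating rises and falls of size at least $t$. By (i), $\mathcal N(\gamma_0)\le n$. So $\mathcal N$ is constant on some interval $[\gamma-3g,\gamma+3g]\subset[\gamma_0,2\gamma_0]$ with $g=\gamma_0/(6n+6)$.

Take a longest sequence at threshold $\gamma+3g$ with maximal total variation. Its turning points are extremal on the adjacent intervals. Its reverse moves, and the variations of the two leftover ends, are below $\gamma-3g$, since otherwise $\mathcal N$ would increase. Moving each turning point by at most one site gives links. By (ii), these have length at most $\ell/20+2$.

Call a link *sharp* if it has two neighbors on each side and all five avoid the defects. Define a new potential by changing the height of each sharp link to $\ln(\tau/\rho_i)$. Each change is $O(\kappa)$ by (IV). We prove (6) for this potential and an odd segment $I$, at first without defects.

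If $I$ contains fewer than eight junctions, the hypothesis suffices. Otherwise let $I^\circ$ run from its first rising link to its last. A link truncated by an end of $I$ is kept, between its extrema, if a rise of $\gamma+2g$ remains, and is dropped otherwise.

Compute $U^\circ,\theta^\circ$ from the junction values in $I^\circ$ alone. Moving the endpoints of a rise to junctions gives

$$U(I)=U^\circ+O(\kappa),\qquad \theta(I)\ge\theta^\circ-O(\kappa)\ge\gamma+2g-O(\kappa).$$

For the last inequality, split the largest rise at a falling link, or add a second rising link.

The piece from the left end of $I$ through the first kept link has $\theta\le\gamma+2g+O(\kappa)$. Its largest rise is that link's height, up to $O(\kappa)$. By (6a) and FKG, the left ends $u$ of $I$ and $u^\circ$ of $I^\circ$ are joined with probability at least $e^{V(u^\circ)-V(u)-C\kappa}$. The right end is similar. It therefore suffices to treat $I^\circ$.

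With defects, keep only the rising links that avoid them. The affected stretches consist of boundedly many pieces. Each is a defect or has $\theta\le\gamma-3g+O(\kappa)$. By (6a) and finite energy, they can be traversed within one slice with probability at least $e^{-C\Gamma}$. The preceding reduction then holds with error $O(\Gamma)$. If fewer than two rising links remain, $U=O(\Gamma)$ and this traversal already gives (6).

We now compare $I^\circ$ with a free chain that has one spin per rising link. Only boundedly many links fail to be sharp within $I^\circ$.

A *cut* of a sharp rising link is the event $\mathcal E_i$. For the other rising links it is the absence of a vertical crossing, and we set $\rho_i=\tau e^{C\kappa-h_i}$.

A *bridge* between successive rising links is a horizontal crossing of both and of the stretch between them, together with vertical crossings of both. By (IV) and FKG its probability is at least $c\rho_i'$. Here $\rho_i'$ is the sharp rate of the falling link between them, or $\tau e^{-h-C\kappa}$ if that link is not sharp, or $e^{-C\Gamma}$ across a defect.

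In each slice choose a horizontal crossing of each rising link, called its *node*. For a sharp link, take it from a barrier across the link and its neighbors. If a window has no cut, duality gives a vertical odd path, which must meet both successive nodes. A bridge joins neighboring nodes.

Measure time in slices, and let window $t$ be $[t,t+2]$. Put $K=\lceil e^{C_1\kappa}\rceil$ with $1\ll C_1\ll C_0$. We explore in rounds. A round starting at $t$ ends at the first $t'\ge t+K$ for which windows $t'-3,t'-2,t'-1$ have no cuts. We then reveal everything before $t'-2$.

Our only information about later times is an absence of cuts, which is an increasing event. Each round can therefore be estimated in the free law. It lasts at most $3K/2$ slices, except with negligible probability. For any nonempty set $A$, its conditional probabilities satisfy

$$P(\text{all links in }A\text{ are cut})\le\prod_Ap_i,\qquad p_i=CnK\rho_i,$$

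$$P(\text{no cuts, and all bridges in }A\text{ occur})\ge\tfrac12\prod_Ap_i',\qquad p_i'=cK\rho_i'.$$

For the first bound, sum over the cut times and group cuts whose boxes overlap in time. An isolated cut contributes $CK\rho_i$ by (IV). A group of $q\ge2$ cuts contributes at most $2K(13n)^{q-1}\prod(\rho_ie^{C\kappa})$ by (10). This is at most $\prod(CK\rho_i)$ for large $C_1$. There are at most $n^{|A|}$ groupings. The second bound follows from trials in disjoint boxes and FKG. All $p_i,p_i'$ are much smaller than $1/n$.

A round consequently dominates, in connectivity, one time unit of Poisson percolation with cut intensities $4p_i$ and bridge intensities $p_i'/(8n)$. To construct the coupling, match each nonempty cut set with the Poisson outcome having that cut set and no bridges. When there are no cuts, retain each bridge with probability $1/(2n)$. A nonempty set $A$ remains with probability at least $\frac14\prod_Ap_i'/(2n)$. This covers all Poisson outcomes with bridge set $A$. The remaining outcomes can be matched arbitrarily.

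This percolation dominates the Ising model with couplings $4p_i$ and $p_i'/(16n)$, to which (I) applies with error $C\ln L$. Its values of $h,U,\theta$ are those of the junctions of $I^\circ$, reduced by $\ln(K\tau)$, with error $O(\kappa+n\ln n)$. Defects add $O(\Gamma)$. Indeed, each sharp link contributes an error of only $O(\ln n)$.

Since rounds last between $K$ and $3K/2$ slices, (6b) follows directly. For (6a), run $3N$ rounds, with $N$ large enough for (I), and sum the equal-time connection probability over the middle $N$. Some deterministic slice then has connected end nodes with at least $c/K$ times the Ising probability. For (6c), run $e^{L^3}$ rounds, count connected pairs of end nodes, and use stationarity. This also loses a factor $c/K$.

These node connections imply the increasing event that horizontal crossings of the end links are connected. By (6a), (10) and FKG, attaching the required endpoints costs $e^{-C\kappa}$. All these losses fit within the stated error. ∎

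We now iterate, removing rare defects in the manner of multiscale analysis [22].

**(VI)** *For $0\le\Delta\le\Delta_0$ there are $s,\zeta>0$ with the following property. For large $L$, the disorder on $L$ bonds can be coupled to Brownian motion so that, with probability at least $1-L^{-3}$, the interval is tame with potential $sB_j$ and error $L^{1/2-\zeta}$.*

Let $M\ge s_0^{-10}$ be a large even integer and put $\delta=1/2000$. Call an interval of at most $M^{40}$ bonds *good* if it is tame with error $M^{16}$ and

$$|\Phi(J)|\le A_j:=M^{j(1/2+\delta)}\quad\text{for its subintervals with }|J|\le M^j,\quad j=38,39,40.$$

Write $s_j^2M^j$ for the variance of $\Phi$ on $M^j$ bonds. Our induction hypothesis is that $M^{40}$ bonds are good with probability at least $1-M^{-500}$, and that $s_{38},s_{39},s_{40}$ are close to $s_0$. By (7), (9) and Hoeffding's inequality, it holds initially for

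$$\Delta\le\Delta_0=cM^{-24},\tag{13}$$

with $s_j=s_0+O(M^{-3})$. We pass from $M$ to $M^3$.

Call an interval *clean* if all its subintervals of at most $M^{40}$ bonds are good. Put $A_{j+1}=M^{1/2+\delta/2}A_j$ for $j\ge40$. Work within $M^{123}$ bonds, divided into blocks of each length $M^j$. We claim that, outside an event of probability $e^{-M^c}$, every clean interval of at most $M^j$ bonds is tame with error $CM^{16}$ and has $|\Phi|\le A_j$, for $40\le j\le123$.

Assume this up to $j$. On a clean interval, build a potential by summing $\Phi$ over successive pieces of length $M^j/2$. By (9), it serves for all subintervals of length at most $M^j$, with error $CM^{16}$. We apply (V) with

$$L=M^{j+1},\qquad\ell=M^j,\qquad n=M^3,\qquad\gamma_0=s_0M^{(j-1)/2}/12.$$

Condition (i) holds because $A_{j-2}\le M^{(j-2)/2+0.07}\ll\gamma_0$.

On a block of length $M^{j-1}$, the variable $\Phi$ is symmetric, and its modulus exceeds $A_{j-1}$ with probability $O(M^{-377})$. Its variance therefore forces each of the events $\pm\Phi\ge3\gamma_0$ to have probability at least $cM^{-0.34}$. By independence, both occur in every run of $\lfloor M/1000\rfloor$ blocks, outside the allowed exception. This gives (ii), and hence tameness.

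Hoeffding's inequality for the independent block variables, truncated at $A_j$, together with (9), gives the bound $A_{j+1}$. Finally, (9) and the bound $|\Phi(J)|\le C|J|$ on the exceptional event give

$$|s_{j+1}-s_j|\le CM^{-3}.\tag{14}$$

This proves the claim.

Within $M^{120}$ bonds, four disjoint bad intervals occur with probability at most $(M^{120-500})^4=M^{-1520}$. Otherwise at most three defects, each of length $O(M^{40})$, cover all bad intervals. Apply (V) with $\ell=M^{94}$, $n=M^{28}$, $\Gamma=CA_{94}$ and the value of $\gamma_0$ for $j=94$. The resulting error is less than $M^{48}$.

By (9), subintervals of length at most $M^j$ then have $|\Phi|\le4A_j+CM^{48}\le M^{j(1/2+\delta)}$ for $j=114,117,120$. This is goodness for $M^3$, with failure probability below $M^{-1500}$. The errors (14) sum over all stages to much less than $s_0$. The induction therefore closes, and the $s_j$ converge to some $s>0$.

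Given $L$, choose a stage and $40\le j\le121$ with $M^{j+1}\le L<M^{j+2}$. With probability $1-O(M^{-377})$ the interval is tame. Its potential is within $O(A_j+M^{18})$ of the partial sums of at least $M$ independent symmetric block variables, each bounded by $A_j$.

Embed these sums in Brownian motion by Skorokhod stopping times. These times have exponential moments on the scale $A_j^2$. Their partial sums differ from $s^2$ times the position by at most $M^{-0.3}L$, except with stretched-exponential probability. The Brownian modulus of continuity proves (VI). ∎

We can now derive the physical results, beginning with (4). Below, $\kappa$ is the error in (VI).

Apply (6c) to the largest rise. By monotonicity, its susceptibility is at most $2/G_L$, so $G_L\le e^{C\kappa-U}$.

For the converse, attach $L$ independent bonds at each end. Suppose the original potential has range at most $\sqrt L/\varepsilon$. With probability bounded below, both attachments fall by more than twice that amount and have no rise above $\varepsilon\sqrt L$. Then (6a), applied to the enlarged even segment, gives an even crossing within time $e^{U+3\varepsilon\sqrt L}$ with probability at least $e^{-3\varepsilon\sqrt L}$.

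By monotonicity, this also holds in the original chain with any top and bottom conditions. That conclusion depends only on the original couplings, and the enlarged chain is tame with probability tending to one. It therefore holds outside a set of original couplings of vanishing probability. Odd connections then decay in time at rate at least $e^{-U-7\varepsilon\sqrt L}$. This bounds the gap to $S^z=1$, which equals $G_L$ by (II).

The end-to-end correlation is at least $e^{h-U-\kappa}$ by (6a). Conversely, wire the two lines bounding the largest rise. By (8), the correlation is at most the product of the end amplitudes of the two outer pieces. Add one bond at each end and apply (III) and (6c) to these pieces. The product is then at most $e^{h-U+C\kappa}$. Together with (VI), this proves (4).

For the bulk correlations we use an enclosure argument. Consider three alternating rises and falls with extremal ends. Suppose that the middle one has height $d$, the outer ones have height at least $d+m$, and all reverse moves are at most $d$. Put $T=e^{d+C\kappa}$.

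By (6a) and (6b), except with probability $e^{C\kappa-m}$, paths of the outer parity cross the triple horizontally in both $[-T,0]$ and $[0,T]$, and cross each outer piece vertically over $[-T,T]$. A path of the middle parity that starts at time zero then cannot traverse either outer piece before leaving the triple.

Decompose the potential into alternating rises and falls at two thresholds $t_0<t_1$. Let $Q_0\subset Q_1$ be the pieces containing $x$. The piece $Q_1$ is formed by repeatedly merging its lowest subpiece with the two neighbors. Suppose that neither end of $Q_0$ is an end of $Q_1$, and that all turning values at threshold $t_0$ in $Q_1$ differ by at least $m$. Then every merger forms a triple as above. We claim that paths of one parity leave $Q_1$ from $x$ with probability at most $Ce^{C\kappa-m}$.

If a merged middle piece contains $Q_0$, this is immediate. Otherwise the two ends of $Q_0$ are removed with outside pieces, say first on the right and then on the left. The first enclosure forces an escaping path of their parity to reach the left end of $Q_0$. To leave the second triple, it must then traverse one of that triple's outer pieces. This proves the claim.

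For Brownian motion on a window of radius $r/3$, the assumptions hold with probability arbitrarily close to one. It suffices to choose $t_1/\sqrt r$, then $t_0/t_1$, and then $m/\sqrt r$ small. With (5), this proves (3).

For the upper bound in (2), consider the probability of reaching distance $\ell$ from $x$ under the most favorable boundary condition. Let $q(\ell)$ be the disorder probability that it exceeds $r^{-2}$ for both parities. Take $\ell\ge\ln^3r$ and $R=e^{\sqrt{\ln\ell}}$. Condition on the couplings within distance $\ell$, and apply (VI) independently on both sides out to distance $R\ell$. Choose

$$t_0=10\sqrt\ell\,\ln\ell,\qquad t_1=\sqrt{R\ell}/\ln^2\ell,\qquad m=\ell^{(1-\zeta)/2}.$$

Outside an event of total probability $C/\ell$, the window is tame and contains $Q_1$. On the same event, the potential varies by at most $t_0/10$ on each cell of length $\ell$, and by at most $\sqrt\ell\ln^6\ell$ on $Q_0$.

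Each turning value is then the extremum of a cell. The difference of two such values contains the independent Gaussian increment of a cell between them. Thus the separation condition fails with conditional probability at most $CR^2m/\sqrt\ell\ll1/R$.

If $Q_0$ and $Q_1$ share an end, both Brownian motions must move by $t_1/2$ in one direction before moving by $2\sqrt\ell\ln^6\ell$ in the other. This has probability at most $C\ln^{16}\ell/R$. Hence

$$q(R\ell)\le R^{-1+o(1)}q(\ell)+C/\ell,$$

and so $q(r/3)\le r^{-1+o(1)}$. The windows around the two spins are independent. By (5), both averages in (2) are at most $r^{-2}+q(r/3)^2$.

For the lower bound, we make $x$ a minimum and $y=x+r$ a maximum of the potential. We may shift either point by one site to match parities. On each of the four half-lines leaving them, let $f(j)$ be the height above $x$, or the depth below $y$, measured by $\Phi$. With $\eta=\zeta/10$, require for all even $j$ beyond a fixed constant that

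$$j^{1/2-\eta}\le f(j)\le j^{1/2+\eta},\tag{15}$$

and that the first $j$ bonds be tame with error $Cj^{1/2-\zeta}$.

Let $p(\ell)$ be the probability that this holds up to $\ell$, with $f\le3\sqrt\ell$ throughout and $f(\ell)\in[\sqrt\ell,2\sqrt\ell]$. For fixed large $R$ and large $\ell$, (VI) and the reflection principle give

$$p(R\ell)\ge cR^{-1/2}p(\ell)-C\ell^{-3}.$$

Thus $p(\ell)\ge\ell^{-1/2-\varepsilon}$ along a geometric sequence, for any fixed $\varepsilon>0$.

Impose these four independent events up to a length between $r/(4R)$ and $r/4$. With conditional probability bounded below, the remaining middle stretch rises almost monotonically by $10\sqrt r$, and the two remaining outer stretches fall likewise by $30\sqrt r$. After also requiring tameness of the whole window, the disorder event has probability at least $r^{-2-5\varepsilon}$.

Let $j<j'$ be successive record positions of $f$, with $j'$ large. Every fall before $j'$ is at most $f(j)-j'^{1/2-4\eta}$. If it ends after $j'^{1-6\eta}$, this follows from the lower bound in (15). Otherwise the upper bound makes it much smaller than $f(j)$.

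This margin dominates the tameness error. Choose the time in (6) to be the exponential of the largest fall before $j'$ plus a multiple of that error. Within this time, the first $j'$ bonds have a horizontal crossing and the first $j$ a vertical one, except with probability $e^{-j'^{1/3}}$. These failure probabilities are summable, and successive crossings intersect.

With probability at least $1/2$, we thus obtain paths in both colors from bounded neighborhoods of $x$ and $y$ along all four half-lines. A vertical crossing of the middle stretch joins the two odd paths. The enclosure around the middle rise joins the two even paths. Finite energy attaches the odd paths of one color and the even paths of the other to $x$ and $y$ at constant cost. By (5), the correlation on this disorder event is bounded below independently of $r$. Since it is nonnegative in every sample, (2) follows. ∎

At $\Delta=0$ one has $s=s_0$, and (4) is the law obtained by Fisher and Young [4] for the Ising chain. Weak interaction changes only the amplitude $s$. For the uniform distribution with $W\le1/2$, (13) gives $\Delta_0\ge cW^{240}$, with no attempt at optimization.

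For every $0<W<1$, the non-universal asymptotic exponents proposed in Ref. [5] are therefore excluded on an interval of nonzero interaction. The gauge transformation used there extends our results to couplings of either sign whose moduli satisfy our assumptions, provided transverse correlations are taken in absolute value.

Our $\Delta_0$ is far below the anisotropies simulated in Ref. [5], and we do not treat $W\ge1$, where the couplings can approach zero. We also leave open a matching lower bound on the longitudinal average and possible logarithmic corrections. Smallness of $\Delta$ beyond $\Delta\le\lambda_-/2$ entered only in (13). Extending the theorem throughout that range thus reduces to verifying the induction hypothesis at a single sufficiently large length.

---

[1] S.-K. Ma, C. Dasgupta and C.-K. Hu, Phys. Rev. Lett. **43**, 1434 (1979).

[2] C. A. Doty and D. S. Fisher, Phys. Rev. B **45**, 2167 (1992).

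[3] D. S. Fisher, Phys. Rev. B **50**, 3799 (1994).

[4] D. S. Fisher and A. P. Young, Phys. Rev. B **58**, 9131 (1998).

[5] K. Hamacher, J. Stolze and W. Wenzel, Phys. Rev. Lett. **89**, 127202 (2002).

[6] N. Laflorencie and H. Rieger, Phys. Rev. Lett. **91**, 229701 (2003).

[7] N. Laflorencie, H. Rieger, A. W. Sandvik and P. Henelius, Phys. Rev. B **70**, 054430 (2004).

[8] M. Kotowski and B. Virág, arXiv:1602.06626.

[9] O. Collin, G. Giacomin and Y. Hu, *Infinite disorder renormalization fixed point for the continuum random field Ising chain*, Probab. Theory Relat. Fields (2024).

[10] M. Kohmoto, M. den Nijs and L. P. Kadanoff, Phys. Rev. B **24**, 5229 (1981). For its SDRG, see E. Carlon, P. Lajkó and F. Iglói, Phys. Rev. Lett. **87**, 277201 (2001).

[11] M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994).

[12] C.-E. Pfister and Y. Velenik, J. Stat. Phys. **88**, 1295 (1997).

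[13] G. Grimmett, *The Random-Cluster Model* (Springer, 2006).

[14] M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971).

[15] C. Rayudu and J. Takahashi, arXiv:2607.10765; S. Bravyi, D. Gosset, Y. Liu and B. Wong, arXiv:2607.14401.

[16] J. Borcea and P. Brändén, Invent. Math. **177**, 541 (2009).

[17] Y.-B. Choe, J. G. Oxley, A. D. Sokal and D. G. Wagner, Adv. Appl. Math. **32**, 88 (2004).

[18] N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant and T.-D. Vuong, *Log-concave polynomials IV*, Proc. STOC (2021).

[19] S. Sheffield, *Random Surfaces*, Astérisque **304** (2005).

[20] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970). We use that spin products in a ferromagnet are positively correlated, and that plus boundary spins maximize their expectations.

[21] P. Le Doussal, C. Monthus and D. S. Fisher, Phys. Rev. E **59**, 4795 (1999).

[22] J. Fröhlich and T. Spencer, Commun. Math. Phys. **88**, 151 (1983).
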